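\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\nn}[1]{\|#1\|_{\circ}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
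\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}

\begin{document}

\begin{center}{\Large \textbf{A universality class for the anti-spherical ensemble\\[4pt] of random matrices}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{24pt}

\begin{abstract}
The anti-spherical ensemble is obtained by deleting $L$ rows and columns from a Haar distributed unitary matrix. We show that, for fixed $L$, a shuffle of the rows is enough to produce its local eigenvalue correlations. Let $\bV$ be any $N\times N$ unitary or orthogonal matrix whose squared Hilbert--Schmidt distance from the monomial matrices is large compared with $\log N$, and put its rows in random order. Near a uniformly chosen point of the unit circle, the eigenvalues of the truncation then converge to the same determinantal process as for Haar measure. For $L=0$ this is the sine process. No independence, smoothness or smallness of the entries is assumed, so the result covers Gram--Schmidt orthonormalizations of iid matrices with finite variance, Hadamard matrices, and quantum graphs on random directed graphs of fixed degree.

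If the rows are also given random phases, we find the universality class exactly: the sine process appears if and only if the distance from $\bV$ to the monomial matrices tends to infinity.
\end{abstract}

\section{Introduction and main results}

Each surface of constant curvature carries a family of non-Hermitian random matrices \cite{Kris2009, Mays2011}. Ginibre matrices belong to the plane, their ratios $\bA^{-1}\bB$ to the sphere, and truncations of Haar distributed unitary matrices to the anti-sphere, or hyperbolic plane. Mays conjectured an anti-spherical counterpart of the circular law \cite[Conjecture 7.26]{Mays2011}, and at the end of \cite{Mays2013} raised the further question of whether the general eigenvalue correlations of truncations are universal. For the plane, bulk universality is now a theorem \cite{MaltOsma2023}, and for the sphere there are the results of \cite{ChafGarcXu2025, Vian2026}. For the anti-sphere the correlations are known under Haar measure on the classical groups \cite{ZyczSomm2000, KhorSommZycz2010, KhorLysy2021}, but we know of no published result beyond exactly solvable ensembles. Since the entries of a unitary matrix are tied together by orthogonality, it is not even clear what the universality class should be.

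This paper answers the question, on the scale of the eigenvalue spacing, when the number of deleted rows is fixed. What matters is that the rows are exchangeable, and that the matrix is not too close to a \textit{monomial} matrix, that is, a unitary matrix with one non-zero entry in each row.

\begin{definition}
Let $\bV$ be an $N\times N$ unitary matrix, $\bP$ a uniformly distributed permutation matrix and $\theta$ an independent uniform angle. The \textit{shuffled ensemble} of $\bV$ consists of the matrices $\bU=e^{i\theta}\bP\bV$.

For any $N\times N$ unitary $\bU$ and $L\geq 0$, let $\bT$ be the matrix left when the last $L$ rows and columns of $\bU$ are deleted. We write $\Xi_L(\bU)$ for the configuration of all $s\in\mathbb{C}$, with multiplicity, such that $e^{s/N}$ is an eigenvalue of $\bT$.
\end{definition}

The angle $\theta$ only selects the point of the unit circle from which the spectrum is viewed. Convergence of point processes will always mean convergence in distribution for the vague topology.

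When $\bU$ is Haar distributed and $L\geq1$, the eigenvalues of $\bT$ form a determinantal process in the unit disk with kernel \cite{ZyczSomm2000}
\begin{align}
\nonumber \frac{L}{\pi}\big((1-|z|^2)(1-|w|^2)\big)^{(L-1)/2}\sum_{j=0}^{N-L-1}\binom{L+j}{j}(z\overline{w})^j .
\end{align}
On setting $z=e^{s/N}$ and $w=e^{s'/N}$ the sum becomes a Riemann sum. Hence $\Xi_L(\bU)$ converges to the determinantal process $\Xi_L^{\infty}$ on the left half plane with kernel
\begin{align}
\label{e:kernel} K_L(s,s')=\frac{(4\,\re s\;\re s')^{(L-1)/2}}{\pi\,(L-1)!}\int_0^1t^Le^{t(s+\overline{s'})}\,dt .
\end{align}
As $\re s\to-\infty$ the density is asymptotic to $L/(4\pi(\re s)^2)$, which is uniform with respect to hyperbolic area. For $L=0$ the Haar limit $\Xi_0^\infty$ is the sine process on the imaginary axis, with kernel $\frac1{2\pi}\int_0^1e^{t(s+\overline{s'})}dt$.

Monomial matrices have to be excluded, since their spectra are unions of regular polygons (see \cite{NajnNike2013} for the limit in that case). We measure the distance from them by
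\begin{align}
\label{e:Delta} \Delta(\bV):=N-\sum_{a,b}|V_{ab}|^4=\sum_{a,b}|V_{ab}|^2\big(1-|V_{ab}|^2\big).
\end{align}
By Lemma \ref{l:dist} below, the squared Hilbert--Schmidt distance from $\bV$ to the monomial matrices lies between $\Delta(\bV)/2$ and $4\Delta(\bV)$.

\begin{theorem}
\label{t:main}
Let $\bV=\bV_N$ be any sequence of unitary matrices with $\Delta(\bV)/\log N\to\infty$. Then, for each fixed $L\geq0$,
\begin{align}
\nonumber \Xi_L(e^{i\theta}\bP\bV)\longrightarrow\Xi_L^{\infty}.
\end{align}
Moreover, the conditional law of the left hand side given $\bP$ converges in probability to the law of $\Xi_L^\infty$.
\end{theorem}

The second statement says that the limit is already seen in a single matrix, for all but a vanishing fraction of the $N!$ orderings of its rows. If each row is also multiplied by a random phase then $\theta$ is redundant, and we obtain a necessary and sufficient condition.

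\begin{theorem}
\label{t:sharp}
Let $\bV=\bV_N$ be any sequence of unitary matrices, and let $\bD$ be a diagonal matrix of independent uniform phases, independent of $\bP$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Delta(\bV)\to\infty$;
\item $\Xi_L(\bD\bP\bV)\to\Xi_L^\infty$ for every $L\geq0$;
\item $\Xi_0(\bD\bP\bV)$ converges to the sine process.
\end{enumerate}
\end{theorem}

We record two consequences of Theorem \ref{t:main}. The first concerns unitary matrices built from iid entries, and includes the case of random signs.

\begin{corollary}
\label{c:gs}
Let $\bX$ be an $N\times N$ matrix whose entries are iid copies of a fixed real or complex variable with mean zero and variance one. Let $\bQ$ be obtained by applying the Gram--Schmidt procedure to its columns, any linearly dependent column being replaced by an independent standard Gaussian vector. Then $\Xi_L(e^{i\theta}\bQ)\to\Xi_L^\infty$ for each fixed $L\geq0$.
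\end{corollary}

\begin{corollary}
\label{c:gaps}
If $\Delta(\bV)/\log N\to\infty$, then the empirical distribution of the normalized spacings between consecutive eigenvalues of $\bP\bV$ converges in probability to the Gaudin--Mehta distribution of the circular unitary ensemble.
\end{corollary}

Fourier and Hadamard matrices have $\Delta=N-1$. At the sparse extreme, a direct sum of $d\times d$ Fourier matrices has $\Delta=N(1-1/d)$. In the latter case $\bP\bV$ and $\bD\bP\bV$ are the evolution operators of a quantum graph on a random directed $d$-regular multigraph. Random matrix statistics for quantum graphs were predicted in \cite{KottSmil1997, Tann2001}, as an instance of the Bohigas--Giannoni--Schmit conjecture; see \cite{BerkGnut2026} for a review and \cite{MaltOsma2026} for results on mesoscopic scales. Our theorems prove the prediction for these graphs, for every $d\geq2$.

The closest earlier work is on random regular graphs. Backhausz and Szegedy \cite{BackSzeg2019} showed, by counting and Gaussian smoothing, that approximate eigenvectors of such graphs are Gaussian. Bulk universality at fixed degree was recently deduced from Gaussian eigenvectors and edge switchings in \cite{Open2026, HeHuanWang2026}. The principle that Gaussian eigenvectors extend a discrete symmetry to a continuous one appears in \cite{Open2026}. We use both of these ideas. However, the argument of \cite{Open2026} also rests on the local tree structure, on a strong local law and on Dyson Brownian motion. For an arbitrary $\bV$ there is no tree, and we work instead with the Liv\v{s}ic reduction of a unitary matrix, which was studied for Haar measure in \cite{Nere2002, BoroOlsh2001, BourNajnNike2013}.

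In Section \ref{s:red} we define the reduction, and obtain a local law on the optimal scale by exchanging two rows (for switchings in local laws, see \cite{BaueKnowYau2017}). In Section \ref{s:samp} we show that reduction to a random set of indices preserves the local eigenvalue statistics. This adapts the sampling of an inverse matrix in \cite{TaoVu2010}. Section \ref{s:dist} shows that the reduction also nearly preserves $\Delta$, and Section \ref{s:evec} that the eigenvectors are Gaussian. In Section \ref{s:lim} we conclude that the reduced matrix is asymptotically Haar distributed up to a scalar, which gives the scaled limit. The necessity of the condition in Theorem \ref{t:sharp} is proved in Section \ref{s:nec}.

\section{Reduced matrices}
\label{s:red}

In this section and the next, $\bU=e^{i\theta}\bP\bV$ with no condition on the unitary matrix $\bV$. All estimates are uniform in $\bV$. They therefore apply to $\bD\bP\bV$, which has the same law as $e^{i\theta}\bP(\bD\bV)$. Constants $C$ do not depend on $N$ or $\bV$, and \textit{tight} means bounded in probability uniformly in $N$ and $\bV$. We write $\|\cdot\|$ for the Euclidean or operator norm, $\bA_{KK'}$ and $v_K$ for submatrices and subvectors, and $\chi$ for an indicator function. The real and imaginary parts of a matrix are its Hermitian ones.

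Let the eigenvalues of $\bU$ be $e^{ix_\lambda/N}$ with $-\pi N<x_\lambda\leq\pi N$. Choose orthogonal eigenvectors $u_\lambda$, depending only on $\bP\bV$, with $\|u_\lambda\|^2=N$. Averaging over $\theta$ gives, for non-negative functions $c$ and $g$,
\begin{align}
\label{e:avg} \E\sum_\lambda c(u_\lambda)g(x_\lambda)=\E\Big[\frac1N\sum_\lambda c(u_\lambda)\Big]\;\frac1{2\pi}\int_{-\pi N}^{\pi N}g(x)\,dx .
\end{align}
The first factor on the right is $1$ when $c(u)=1$ or $c(u)=|u(j)|^2$. In particular the number of $x_\lambda$ in a bounded interval is tight, and so is $\max_\lambda|x_\lambda|^{-1}$.

We will study
\begin{align}
\label{e:F} \bF(s):=\frac{\1+e^{-s/N}\bU}{\1-e^{-s/N}\bU}=\sum_\lambda f_s(x_\lambda)\,u_\lambda u_\lambda^\dagger,\qquad f_s(x):=\frac1N\coth\frac{s-ix}{2N}.
\end{align}
Note that $f_0=ih_N$, where $h_N(x):=N^{-1}\cot(x/2N)=2/x+O(1/N)$ on $|x|\le\pi N$. For $1\leq y\leq N$ and $|x|\leq\pi N$ we have the elementary bounds
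\begin{align}
\label{e:f1} \re f_y(x)&\geq\frac{1}{2y}\,\chi_{|x|\leq y},\\
\label{e:f2} \big|h_N(x)\chi_{|x|>y}-\im f_y(x)\big|&\leq\re f_y(x),\\
\label{e:f3} |f_s(x)-f_y(x)|&\leq Cy/x^2\qquad(|s|\leq y,\ |x|\geq2y).
\end{align}
The first two follow, with $a=y/N$ and $t=x/N$, from
\begin{align}
\nonumber Nf_y(x)=\frac{\sinh a+i\sin t}{\cosh a-\cos t},\qquad h_N-\im f_y=\cot\frac t2\,\tanh\frac a2\;\re f_y .
\end{align}
The third follows from $\coth A-\coth B=\sinh(B-A)/(\sinh A\sinh B)$ and $|\sinh A|\geq|\sin\im A|$.

\begin{definition}
Let $\bA$ be a contraction not having $1$ as an eigenvalue, and let $K$ be a set of indices. The \textit{reduction} of $\bA$ to $K$ is
\begin{align}
\nonumber \cR_K(\bA):=\bA_{KK}+\bA_{KK^c}(\1-\bA_{K^cK^c})^{-1}\bA_{K^cK}.
\end{align}
\end{definition}

The inverse exists, because a vector fixed by $\bA_{K^cK^c}$ would be fixed by the contraction $\bA$. Owing to $\theta$, the matrix $\cR_K(\bU)$ is defined almost surely.

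\begin{lemma}
\label{l:red}
\begin{enumerate}[(a)]
\item If $(\bA\psi)_b=\psi_b$ for all $b\notin K$, then $(\bA\psi)_K=\cR_K(\bA)\psi_K$.
\item Permuting the rows of $\bA$ that are indexed by $K$ permutes the rows of $\cR_K(\bA)$ in the same way.
\item We have
\begin{align}
\label{e:cayley} \frac{\1+\cR_K(\bA)}{\1-\cR_K(\bA)}=\Big(\frac{\1+\bA}{\1-\bA}\Big)_{KK}.
\end{align}
Consequently $\cR_K(\bA)$ is a contraction, it is unitary if $\bA$ is, and it can be computed by removing one index at a time.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are immediate from the definition. Equation (\ref{e:cayley}) is the Schur complement formula for $((\1-\bA)^{-1})_{KK}$. Finally, $\bA$ is a contraction exactly when $(\1+\bA)/(\1-\bA)$ has non-negative real part, and it is unitary exactly when this real part vanishes.
\end{proof}

The following estimate is our local law. It does not use $\theta$.

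\begin{proposition}
\label{p:local}
If $|K|=k\leq N/2$ and $0<\rho<1$, then
\begin{align}
\nonumber \E\|\cR_K(\rho\bP\bV)\|^2\leq\frac{C_k}{N(1-\rho)}.
\end{align}
\end{proposition}

\begin{proof}
Put $\bA=\rho\bP\bV$ and fix $j\in K$. Let $\psi$ be the vector with $\psi_K=e_j$ and $\psi_b=(\bA\psi)_b$ for $b\notin K$. Then $\|\psi\|^2-1\leq\rho^2\|\psi\|^2$, so $\|\psi\|^2\leq(1-\rho)^{-1}$. Hence an independent uniform index $a\notin K$ satisfies $\E|\psi_a|^2\leq2/(N(1-\rho))$.

Let $\bB=\cR_{K\cup\{a\}}(\bA)$. Applying Lemma \ref{l:red}(a) to both $K$ and $K\cup\{a\}$ gives
\begin{align}
\nonumber \psi_a=B_{aj}+B_{aa}\psi_a,\qquad \cR_K(\bA)_{ij}=B_{ij}+B_{ia}\psi_a\quad(i\in K).
\end{align}
The first identity shows that $|B_{aj}|\leq2|\psi_a|$. Given $a$, exchanging rows $i$ and $a$ preserves the law of $\bA$, so $\E|B_{ij}|^2=\E|B_{aj}|^2$ by Lemma \ref{l:red}(b). The second identity now gives $\E|\cR_K(\bA)_{ij}|^2\leq9\,\E|\psi_a|^2$.
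\end{proof}

Take $k=1$, and absorb a scalar phase into $\bV$. By (\ref{e:cayley}), $N^{-1}\Tr(\1+z\bP\bV)(\1-z\bP\bV)^{-1}\to1$ in mean for each fixed $|z|<1$. So the empirical eigenvalue distribution of $\bP\bV$ tends in probability to the uniform distribution on the circle, uniformly in $\bV$.

For the finer consequences we recall Kolmogorov's inequality \cite{Zygm2002}: if $\phi$ is analytic on the closed unit disk and $\phi(0)=0$, then $\Pr(|\phi(e^{i\theta})|>t)\leq Ct^{-1}\E|\re\phi(e^{i\theta})|$.

\begin{proposition}
\label{p:cons}
Let $1\leq y\leq N$, $R\geq2y$ and $|K|=k\leq N/2$. Then
\begin{align}
\label{e:rep} \bF(s)_{KK}=\1+\sum_{|x_\lambda|\leq R}\big(f_s(x_\lambda)-f_y(x_\lambda)\big)\,u_{\lambda,K}u_{\lambda,K}^\dagger+\bE(s),
\end{align}
where $\E\min\big(1,\sup_{|s|\leq y}\|\bE(s)\|\big)\leq C_k(y^{-1/2}+y/R)$. Furthermore, for every index $j$, $t>0$ and $M\geq2$,
\begin{align}
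\label{e:weak} \Pr\big(|F_{jj}(y)-1|>t\big)&\leq\frac{C}{t\sqrt y},\\
\label{e:deloc} \E\frac1N\sum_\lambda|u_\lambda(j)|^2\chi_{|u_\lambda(j)|>M}&\leq\frac CM .
\end{align}
\end{proposition}

\begin{proof}
By (\ref{e:cayley}) and Proposition \ref{p:local} with $\rho=e^{-y/N}$,
\begin{align}
\label{e:local} \E\min\big(1,\|\bF(y)_{KK}-\1\|\big)\leq4\,\E\|\cR_K(\rho\bU)\|\leq C_k\,y^{-1/2}.
\end{align}
The error $\bE(s)$ is $\bF(y)_{KK}-\1$ plus the terms with $|x_\lambda|>R$. These terms are bounded using (\ref{e:f3}) and (\ref{e:avg}), which proves the first claim.

The variable $Z=\re F_{jj}(y)$ is non-negative, and its average over $\theta$ is $1$. So $\E|Z-1|=2\,\E(1-Z)_+\leq Cy^{-1/2}$ by (\ref{e:local}), and Kolmogorov's inequality gives (\ref{e:weak}).

In (\ref{e:deloc}) we may assume $M^2\leq N$, and we take $y=M^2/4$. By (\ref{e:f1}),
\begin{align}
\nonumber \sum_{|x_\lambda|\leq y}|u_\lambda(j)|^2\chi_{|u_\lambda(j)|>M}\leq2yZ\chi_{Z>2}\leq4y|Z-1| .
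\end{align}
By (\ref{e:avg}) the mean of the left hand side is $y/\pi$ times the left hand side of (\ref{e:deloc}).
\end{proof}

Combining (\ref{e:deloc}) with (\ref{e:avg}) we have
\begin{align}
\label{e:ui} \E\sum_{|x_\lambda|\leq R}\frac1N\sum_{a=1}^N|u_\lambda(a)|^2\chi_{|u_\lambda(a)|>M}\leq\frac{CR}{M}.
\end{align}

\section{Eigenvalues of the reduced matrix}
\label{s:samp}

Let $J$ be the set of the last $L$ indices. We collect the eigenvalues of $\bU$, and the eigenvector components in $J$, into the matrix-valued measure
\begin{align}
\nonumber \mu_{\bU}(g):=\sum_\lambda g(x_\lambda)\,\big(1\oplus u_{\lambda,J}u_{\lambda,J}^\dagger\big),\qquad g\in C_c(\mathbb{R}).
\end{align}
Let $S$ be an independent, uniformly chosen list of $m$ distinct indices outside $J$, and put
\begin{align}
\nonumber K=J\cup S,\qquad k=L+m,\qquad\bW=\cR_K(\bU).
\end{align}
We define $\mu_{\bW}$ in the same way as $\mu_\bU$, with $k$ in place of $N$.

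\begin{proposition}
\label{p:samp}
Fix $g\in C_c(\mathbb{R})$ and $r>0$. As $m\to\infty$,
\begin{align}
\nonumber \mu_{\bU}(g)-\mu_{\bW}(g)\to0\qquad\mathrm{and}\qquad\max_{|x_\lambda|\leq r}k^{-1/2}\|(\1-\bW)u_{\lambda,K}\|\to0
\end{align}
in probability, uniformly in $N\geq k$ and $\bV$.
\end{proposition}

\begin{proof}
Here $o(1)$ denotes a quantity whose norm tends to zero in probability, with the stated uniformity, as first $m\to\infty$ and then $R\to\infty$.

Let $\bH=-i\bF(0)=\sum_\lambda h_N(x_\lambda)u_\lambda u_\lambda^\dagger$, and let $\bH''$ be the part of this sum with $|x_\lambda|>R$. For each index $j$, (\ref{e:avg}) gives
\begin{align}
\nonumber \E\frac1N\sum_{a=1}^N|H''_{aj}|^2=\E\sum_{|x_\lambda|>R}h_N(x_\lambda)^2|u_\lambda(j)|^2\leq\frac CR .
\end{align}
So each off-diagonal entry of $\bH''_{KK}$ with an index in $S$ has mean square at most $C/R$. For the other entries, (\ref{e:f2}) gives $-\re\bF(R)\leq\bH''-\im\bF(R)\leq\re\bF(R)$. Thus $\|\bH''_{JJ}\|\leq2\|\bF(R)_{JJ}\|$, which by (\ref{e:local}) is at most $4$ outside an event of probability $O(R^{-1/2})$. Likewise $|H''_{aa}|\leq2|F_{aa}(R)|$, and by (\ref{e:weak})
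\begin{align}
\nonumber \Pr\Big(\max_{a\in S}|F_{aa}(R)-1|>\epsilon k\Big)\leq\frac{C}{\epsilon\sqrt R}.
\end{align}
Altogether $k^{-1}\bH''_{KK}=o(1)$ and $k^{-1/2}\bH''_{KJ}=o(1)$.

For fixed $R$, the vectors $k^{-1/2}u_{\lambda,K}$ with $|x_\lambda|\leq R$ become orthonormal as $m\to\infty$. Indeed, the components in $J$ are tight, and the rest of each inner product is a sample average from a population with mean asymptotic to $0$ or $1$. After truncation at height $M$ this average has conditional variance at most $M^4/m$, and the truncation error is controlled by (\ref{e:ui}). So there are exactly orthonormal vectors $\xi_\lambda$, whose distances from the $k^{-1/2}u_{\lambda,K}$ tend to zero in probability as $m\to\infty$. It follows that
\begin{align}
\label{e:AB} \bA:=\frac{\bH_{KK}}{k}=\sum_{|x_\lambda|\leq R}\frac2{x_\lambda}\xi_\lambda\xi_\lambda^\dagger+o(1),\qquad \bB:=\frac{\bH_{KJ}}{\sqrt k}=\sum_{|x_\lambda|\leq R}\frac2{x_\lambda}\xi_\lambda u_{\lambda,J}^\dagger+o(1).
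\end{align}
In particular $\|\bA\|$ and $\|\bB\|$ are bounded in probability as $m\to\infty$.

Write the eigenvalues of $\bW$ as $e^{ix'/k}$, with eigenvectors $u'$ of squared norm $k$. By (\ref{e:cayley}), $\bA$ has the same eigenvectors, with eigenvalues $h_k(x')=2/x'+O(1/k)$. So the $x'$, like the $x_\lambda$, stay away from $0$ in probability, and we may assume that $g$ vanishes near $0$. Then $\tilde g(t)=g(2/t)$ and $G(t)=\tilde g(t)/t^2$ belong to $C_c(\mathbb{R}\backslash\{0\})$.

Weyl's inequality and (\ref{e:AB}) give $\sum g(x')-\sum g(x_\lambda)=o(1)$. For the weighted sums,
\begin{align}
\nonumber \sum g(x')u'_Ju_J'^{\dagger}=k\,\tilde g(\bA)_{JJ}+o(1)=\bB^\dagger G(\bA)\bB+o(1)=\sum_\lambda g(x_\lambda)u_{\lambda,J}u_{\lambda,J}^\dagger+o(1).
\end{align}
The first step uses $\sum h_k(x')^2\|u'_J\|^2=\|\bB\|_{\HS}^2$. The last uses (\ref{e:AB}) and the fact that $\bA\mapsto G(\bA)$ is uniformly continuous in operator norm, independently of the dimension.

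Finally, if $|x_\lambda|\leq r$ then $\xi_\lambda=\frac12x_\lambda\bA\xi_\lambda+o(1)$ by (\ref{e:AB}). Since $(\1-\bW)\bA=-i(\1+\bW)/k$, we get $(\1-\bW)\xi_\lambda=o(1)$.
\end{proof}

\section{Distance from the monomial matrices}
\label{s:dist}

We begin with two simple lemmata.

\begin{lemma}
\label{l:dist}
Every monomial $\bM$ satisfies $\|\bV-\bM\|_{\HS}^2\geq\Delta(\bV)/2$. There is a monomial $\bM$ for which $N-\Tr\bM^\dagger\bV$ is real and lies in $[0,2\Delta(\bV)]$, and so $\|\bV-\bM\|^2_{\HS}\leq4\Delta(\bV)$.
\end{lemma}

\begin{proof}
Put $r_a=\sum_b|V_{ab}|^4$, so that $\Delta=\sum_a(1-r_a)$. Let $p_a$ be the squared modulus of the entry of $\bV$ at the position occupied by $\bM$ in row $a$. The first claim follows from $1-r_a\leq1-p_a^2\leq2(1-p_a)$.

The entries with $|V_{ab}|^2>1/2$ lie in distinct rows and columns. Choose $\bM$ to occupy all of these positions, with phases such that $\Tr\bM^\dagger\bV=\sum_a\sqrt{p_a}$. A row containing such an entry has $r_a\leq p_a$, and any other row has $r_a\leq1/2$. In both cases $1-\sqrt{p_a}\leq2(1-r_a)$.
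\end{proof}

\begin{lemma}
\label{l:stop}
Let $X_N,X_{N-1},\dots,X_m$ be an adapted complex sequence. Suppose that, whenever $|X_p-X_N|\leq t$, the conditional mean and conditional mean square of $X_{p-1}-X_p$ have modulus at most a constant $b_p$. If $b:=\sum_{p>m}b_p\leq t/2$, then $\Pr(|X_m-X_N|>t)\leq4b/t^2$.
\end{lemma}

\begin{proof}
Stop the sequence when it first moves further than $t$ from $X_N$. The total drift is at most $t/2$ and the martingale part has variance at most $b$. Now apply Chebyshev's inequality.
\end{proof}

Now remove the indices of $\bU$ one at a time, in random order. To remove an index $b$ we only need to reveal which row $a$ was put in position $b$, and the phase $\omega$ it was given. The remaining rows are still in uniformly random order, with independent phases if $\bD$ is present. So, up to left multiplication by a monomial matrix, the successive reductions form the following Markov chain. From a $p\times p$ unitary $\bW$, choose a row $a$ and a column $b$ independently and uniformly, and pass to
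\begin{align}
\label{e:step} W'_{ij}=W_{ij}+\zeta W_{ib}W_{aj}\quad(i\neq a,\ j\neq b),\qquad\zeta=\frac{\omega}{1-\omega t},\qquad t=W_{ab}.
\end{align}
For $\bU=e^{i\theta}\bP\bV$ the chain starts at $e^{i\theta}\bV$ and $\omega=1$. For $\bU=\bD\bP\bV$ it starts at $\bV$ and $\omega$ is a uniform phase, in which case
\begin{align}
\label{e:zeta} \mathbb{E}_\omega\,\zeta=0,\qquad\mathbb{E}_\omega|\zeta|^2=(1-|t|^2)^{-1}\qquad(|t|<1).
\end{align}
If $|t|=1$ then the term containing $\zeta$ in (\ref{e:step}) vanishes.

\begin{lemma}
\label{l:drift}
Write $\Delta=\Delta(\bW)$ and $\Delta'=\Delta(\bW')$. If $\omega$ is uniform then
\begin{align}
\nonumber |\E(\Delta'-\Delta)|+\E|\Delta'-\Delta|^2\leq C(\Delta+\Delta^2)/p^2 .
\end{align}
If $\omega=1$, the same holds with $C/p$ added to the right hand side.
\end{lemma}

\begin{proof}
Put $r_a=\sum_j|W_{aj}|^4$, $c_b=\sum_i|W_{ib}|^4$ and $Y_{ij}=W_{ij}|W_{ij}|^2$. Since $|Y_{ij}|$ is dominated by a doubly stochastic matrix, $\|\bY\|\leq1$. Also $\|\bW-\bY\|_{\HS}^2\leq\Delta$ by (\ref{e:Delta}). Expanding the fourth powers in (\ref{e:step}) gives
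\begin{align}
\nonumber \Delta'-\Delta={}&-1+r_a+c_b-|t|^4-|\zeta|^4(r_a-|t|^4)(c_b-|t|^4)\\
\label{e:expand} &-4\,\re\big(\zeta\alpha+|\zeta|^2\zeta\beta\big)+O(|\zeta|^2\gamma),
\end{align}
where, with sums over $i\neq a$ and $j\neq b$,
\begin{align}
\nonumber \alpha=\sum\overline{Y}_{ij}W_{ib}W_{aj},\qquad\beta=\sum\overline{W}_{ij}Y_{ib}Y_{aj},\qquad\gamma=\sum|W_{ij}W_{ib}W_{aj}|^2 .
\end{align}
Let $q=1-|t|^2$. Then $|\alpha|\leq q$ and $|\beta|\leq q^3$, while $\gamma$, $r_a-|t|^4$ and $c_b-|t|^4$ are at most $q^2$. Since $|\zeta|q\leq2$, the increment (\ref{e:expand}) is bounded.

Consider first the pairs $(a,b)$ with $|t|^2>1/2$. There are at most $p$ of them, so for $\omega=1$ they contribute $O(1/p)$. In general the increment equals $-4\,\re\zeta\alpha+O(q+|\zeta|^2q^2)$. For uniform $\omega$ its mean and mean square are therefore $O(q)$, by (\ref{e:zeta}). The sum of $q$ over these pairs is at most $2\Delta$.

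For the remaining pairs $\zeta=\omega+O(|t|)$ and $|\zeta|^4=1+4\,\re\omega t+O(|t|^2)$. Restoring the terms $i=a$ and $j=b$ in the sums we find
\begin{align}
\nonumber \alpha=(\bW\bY^\dagger\bW)_{ab}-(r_a+c_b)t+O(|t|^2),\qquad\beta=(\bY\bW^\dagger\bY)_{ab}+O(|t|^2).
\end{align}
So (\ref{e:expand}) becomes
\begin{align}
\label{e:small} \Delta'-\Delta=-(1-r_a)(1-c_b)-4\,\re\omega G_{ab}+O\big(|t|^2+|\alpha|^2+|\beta|^2+\gamma\big),
\end{align}
where $G_{ab}=(\bW\bY^\dagger\bW+\bY\bW^\dagger\bY)_{ab}+(r_ac_b-r_a-c_b)W_{ab}$, so that $\|\bG\|\leq5$.

Summing over these pairs, we have $\sum(1-r_a)(1-c_b)\leq\Delta^2$ and $\sum|t|^2\leq2\Delta$, and also $\sum\gamma\leq\sum_{i,j}|W_{ij}|^2(1-|W_{ij}|^2)^2\leq\Delta$. Both $\bW\bY^\dagger\bW$ and $\bY\bW^\dagger\bY$ are within $2\sqrt\Delta$ of $\bW$ in Hilbert--Schmidt norm, and hence $\sum(|\alpha|^2+|\beta|^2+|G_{ab}|^2)\leq C\Delta$. This bounds the mean square of (\ref{e:small}), and the mean of every term except $\re\omega G_{ab}$. That term has mean zero if $\omega$ is uniform. If $\omega=1$, we use that the sum of all entries of $\bG$ has modulus at most $5p$, and that at most $p$ entries have been omitted.
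\end{proof}

\begin{proposition}
\label{p:dist}
Assume the hypothesis of Theorem \ref{t:main}, or condition (i) of Theorem \ref{t:sharp}, and let $\bU$ be the corresponding matrix. There are $c>0$ and $m=m(N)\to\infty$ such that, for a uniformly chosen set $S$ of $m$ indices, $\Pr\big(\Delta(\cR_S(\bU))\geq cm\big)\to1$.
\end{proposition}

\begin{proof}
Let $\Delta_0=\Delta(\bV)$ and $m=\min(N,\lceil A\Delta_0\rceil)$. Apply Lemma \ref{l:stop} to the values of $\Delta$ along the chain, with $t=\Delta_0/2$. By Lemma \ref{l:drift} we can take $b\leq C\Delta_0/A$, with an extra $C\log N$ if $\omega=1$. For a large constant $A$, and large $N$, this is at most $\Delta_0/4$. Hence $\Delta(\cR_S(\bU))\geq\Delta_0/2$ with probability at least $1-4/\Delta_0$.
\end{proof}

\section{Eigenvector distribution}
\label{s:evec}

\subsection{Approximate eigenvectors}

Although an eigenvector of $\bP\bV$ depends on $\bV$, we will now see that no test fixed in advance can distinguish it from a random rearrangement of its own entries. We need the concentration of measure on the symmetric group.

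\begin{lemma}[Maurey; see {\cite[Chapter 7]{MilmSche1986}}]
\label{l:maurey}
If a set contains at least half of the permutations of $N$ symbols, then the proportion of permutations that differ from each of its members in more than $tN$ places is at most $2e^{-t^2N/64}$.
\end{lemma}

On $\mathbb{C}^N$ we use the normalized norm $\nn{v}=N^{-1/2}\|v\|$. Let $\mathcal{C}_M$ be the set of vectors whose entries have modulus at most $M$. For $\Phi:\mathbb{C}^N\to\mathbb{R}$, let $\overline\Phi(v)$ be the average of $\Phi$ over all rearrangements of $v$.

\begin{proposition}
\label{p:generic}
For $0<\epsilon<1$ and $M\geq1$ there is $\eta>0$ with the following property. Let $\bV$ be unitary and let $\Phi$ be $1$-Lipschitz for $\nn{\cdot}$. With probability tending to one, uniformly in $\bV$ and $\Phi$, every $\psi$ that lies within $\epsilon$ of $\mathcal{C}_M$ and has $\nn{\bP\bV\psi-\psi}\leq\eta$ satisfies
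\begin{align}
\label{e:generic} |\Phi(\psi)-\overline\Phi(\psi)|\leq7\epsilon .
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal{B}$ be the set of vectors within $2\epsilon$ of $\mathcal{C}_M$ at which $|\Phi-\overline\Phi|>5\epsilon$. Two rearrangements of a vector in $\mathcal{C}_M$ that differ in at most $tN$ places are within $2M\sqrt t$ of each other. By Lemma \ref{l:maurey}, $\Phi$ therefore concentrates about its median on the rearrangements of such a vector, and hence about its mean. So there is $c=c(\epsilon,M)>0$ such that, for large $N$, a proportion at most $e^{-cN}$ of these rearrangements have $|\Phi-\overline\Phi|>\epsilon$. Since $\Phi-\overline\Phi$ is $2$-Lipschitz,
\begin{align}
\label{e:Bsmall} \text{every permutation invariant probability measure gives $\mathcal{B}$ mass at most $e^{-cN}$.}
\end{align}

Choose $\eta\in(0,1)$ so that $\eta+32M\sqrt\eta/\epsilon+64M^2\eta/\epsilon^2\leq c/2$, and put $\rho=1-\eta$ and $\bA=\1-\rho\bP\bV$. The eigenvalues of $\bP\bV$ are asymptotically uniform, so with probability tending to one
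\begin{align}
\label{e:good} |\det\bA|^2\leq e^{\eta N},\qquad N^{-1}\|\bA^{-1}\|_{\HS}^2\leq1/\eta .
\end{align}
Let $\mathcal{E}$ be the set of $\bP$ for which (\ref{e:good}) holds and some admissible $\psi$ violates (\ref{e:generic}). We must show that $\Pr(\mathcal{E})\to0$.

Fix $\bP\in\mathcal{E}$ and such a $\psi$. Let $g$ be a complex Gaussian vector with density
\begin{align}
\nonumber \Gamma(v)=(\pi\sigma^2)^{-N}e^{-N\nn{v}^2/\sigma^2},\qquad\sigma=\epsilon\sqrt\eta/2,
\end{align}
and put $\varphi=\psi+\bA^{-1}g$. By (\ref{e:good}) and Markov's inequality, with probability at least $1/2$ we have both $\nn{\varphi-\psi}\leq\epsilon$ and $\nn{g}\leq2\sigma$. On this event $\varphi\in\mathcal{B}$. The density of $\varphi$ is $|\det\bA|^2\,\Gamma(g)$, where $g=\varphi-\rho\bP\bV\varphi-\bA\psi$.

Let $q(\varphi)$ be a nearest point to $\rho\bV\varphi$ in the lattice $\eta\,\mathbb{Z}[i]^N$. The map $q$ does not depend on $\bP$. Since $\nn{\bA\psi}\leq(M+2)\eta$, the vector $v=\varphi-\bP q(\varphi)$ satisfies $\nn{v-g}\leq4M\eta$. When $\nn g\leq2\sigma$ it follows that
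\begin{align}
\nonumber \frac1N\log\frac{\Gamma(g)}{\Gamma(v)}\leq\frac{16M\eta\sigma+16M^2\eta^2}{\sigma^2}\leq\frac c2-\eta .
\end{align}
Hence every $\bP\in\mathcal{E}$ satisfies
\begin{align}
\label{e:plant} \frac12\leq e^{cN/2}\int_{\mathcal{B}}\Gamma\big(\varphi-\bP q(\varphi)\big)\,d\varphi .
\end{align}

Now average the right hand side over all $\bP$. For a fixed lattice point $q$, the function $\varphi\mapsto\E\Gamma(\varphi-\bP q)$ is a permutation invariant probability density, and it depends only on the multiset of entries of $q$. For $\varphi\in\mathcal{B}$ we have $\|q(\varphi)/\eta\|^2\leq C'N$, where $C'=(M+3)^2/\eta^2$. For any $t>0$, the number of multisets that occur is therefore at most
\begin{align}
\nonumber e^{tC'N}\prod_{z\in\mathbb{Z}[i]\backslash\{0\}}\big(1-e^{-t|z|^2}\big)^{-1}.
\end{align}
The product converges, so this number is $e^{o(N)}$. Bounding the averaged integrand in (\ref{e:plant}) by the sum over all these multisets, and applying (\ref{e:Bsmall}) to each term, gives $\Pr(\mathcal{E})\leq2e^{-cN/2+o(N)}$.
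\end{proof}

\subsection{The Gaussian limit}

Write $\nu_\psi$ for the empirical distribution of the entries of a vector $\psi$. By a \textit{normalized combination} we mean a vector $\psi=\sum_{|x_\lambda|\leq R}c_\lambda u_\lambda$ with $\sum|c_\lambda|^2=1$.

\begin{proposition}
\label{p:gauss}
Let $\bU$ be as in Proposition \ref{p:dist}, and fix $R$. The largest bounded Lipschitz distance between $\nu_\psi$ and the standard complex Gaussian distribution, over all normalized combinations $\psi$, tends to zero in probability.
\end{proposition}

\begin{proof}
We write $\bU=\bP\widetilde\bV$, where $\widetilde\bV$ is $e^{i\theta}\bV$ or $e^{i\theta}\bD\bV$. Take $m$ and $S$ from Proposition \ref{p:dist}, and let $\bW=\cR_S(\bU)$. Let $\bP'$ be a new uniform $m\times m$ permutation matrix and put $\bV'=\bP'^{-1}\bW$. The rows of $\bW$ are exchangeable by Lemma \ref{l:red}(b), so $\bV'$ is independent of $\bP'$. Thus Proposition \ref{p:generic} applies to both $\bU=\bP\widetilde\bV$ and $\bW=\bP'\bV'$. Fix a countable convergence determining family of bounded $1$-Lipschitz functions $f$ on $\mathbb{C}$. We use the tests
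\begin{align}
\nonumber \Phi_f(v)=\frac1N\sum_af\big((\widetilde\bV v)_a\big),
\end{align}
and their analogues for $\bV'$.

Suppose the proposition is false. Then along a subsequence, with probability bounded below, some $\nu_\psi$ stays a fixed distance from the Gaussian. After discarding events of small total probability, and passing to a further subsequence, we can choose one such outcome for each $N$ so that the following hold along the resulting deterministic sequence.
\begin{enumerate}[(a)]
\item Both $\nu_\psi$ and $\nu_{\psi_S}$ converge, together with their second absolute moments, to a law $\nu$ which has $\int|z|^2d\nu=1$ and is not the standard complex Gaussian. Here we use the tightness of the number of terms in $\psi$, and (\ref{e:ui}) along a rapidly increasing sequence of $M$, to get uniform integrability. The claim for $\psi_S$ is then the law of large numbers for sampling from the tuples $(u_\lambda(a))_{|x_\lambda|\leq R}$.
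\item $\int z\,d\nu=0$. Indeed $\E\sum_{|x_\lambda|\leq R}|N^{-1}\sum_au_\lambda(a)|^2=R/(\pi N)$ by (\ref{e:avg}).
\item $\kappa:=N^{-1}\sum_{a,b}\widetilde V_{ab}^2$ stays away from $1$. Indeed the law of $\kappa$ is rotation invariant.
\item $\Delta(\bV')\geq cm$ and $m^{-1/2}\|\bW\psi_S-\psi_S\|\to0$. These come from Proposition \ref{p:dist} and from Proposition \ref{p:samp} with $L=0$.
\item For each $f$, and each rational $\epsilon$ and $M$, the conclusion of Proposition \ref{p:generic} holds for both $\bU$ and $\bW$ once $N$ is large. This is arranged by a diagonal argument.
\end{enumerate}

Since $\nn{\bU\psi-\psi}\leq R/N$, we have $\Phi_f(\psi)=\int f\,d\nu_{\bU\psi}\to\int f\,d\nu$. By (a) and (e), $\Phi_f(\psi)-\overline\Phi_f(\psi)\to0$. Let $X$ be a vector with iid entries of law $\nu$. Then $\nu_X$ and $\nu_\psi$ both tend to $\nu$ in the quadratic Wasserstein distance, which means that some rearrangement of $X$ is within $o(1)$ of $\psi$ in probability. As $\overline\Phi_f$ is bounded, Lipschitz and permutation invariant, $\overline\Phi_f(\psi)-\E\Phi_f(X)\to0$. The same reasoning applies to $\psi_S$ and $\bV'$, by (d). So we have the weak limits
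\begin{align}
\label{e:fixed} \frac1N\sum_a\mathrm{Law}\Big(\sum_b\widetilde V_{ab}X_b\Big)\to\nu,\qquad\frac1m\sum_a\mathrm{Law}\Big(\sum_bV'_{ab}X_b\Big)\to\nu .
\end{align}

Every law in the first limit has second absolute moment $1$, as does $\nu$. We may therefore integrate $z^2$, and by (b) this gives $\kappa\int z^2d\nu\to\int z^2d\nu$. By (c), $\int z^2d\nu=0$. So $\nu$ has the same moments as the standard complex Gaussian up to second order. With $\hat\nu(\xi)=\int e^{i\re\xi z}d\nu$, the bounded non-decreasing function
\begin{align}
\nonumber d(t)=\sup_{0<|\xi|\leq t}|\xi|^{-2}\big|\hat\nu(\xi)-e^{-|\xi|^2/4}\big|
\end{align}
then tends to zero as $t\to0$.

The second limit in (\ref{e:fixed}) says that $m^{-1}\sum_a\prod_b\hat\nu(V'_{ab}\xi)\to\hat\nu(\xi)$, while $\prod_be^{-|V'_{ab}\xi|^2/4}=e^{-|\xi|^2/4}$. Comparing the products factor by factor,
\begin{align}
\nonumber d(t)\leq\liminf\frac1m\sum_{a,b}|V'_{ab}|^2\,d\big(|V'_{ab}|\,t\big).
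\end{align}
The weights $|V'_{ab}|^2/m$ sum to $1$, and by (d) they give $1-|V'_{ab}|^2$ a mean of at least $c$. So the entries with $|V'_{ab}|^2\leq1-c/2$ carry weight at least $c/2$. It follows that $d(t)\leq d(t\sqrt{1-c/2})$. Iterating gives $d=0$, which contradicts (a).
\end{proof}

By the Cram\'er--Wold device, the joint empirical distribution of the tuples $(u_\lambda(a))_{|x_\lambda|\leq R}$ is asymptotically standard complex Gaussian as well.

\section{Scaled limit}
\label{s:lim}

Throughout this section $\bU$ is as in Proposition \ref{p:dist}. We return to the notation $K=J\cup S$ and $\bW=\cR_K(\bU)$ of Section \ref{s:samp}, now with $m\geq2$ held fixed as $N\to\infty$.

\begin{proposition}
\label{p:haar}
Let $\phi$ be uniform on $[0,2\pi]$ and independent of $\bU$ and $S$. Then $e^{i\phi/k}\bW$ converges in distribution to a Haar distributed element of $U(k)$.
\end{proposition}

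\begin{proof}
By Proposition \ref{p:gauss}, conditionally on $\bU$ the vectors $u_{\lambda,S}$ with $|x_\lambda|\leq R$ are asymptotically independent standard Gaussian vectors in $\mathbb{C}^m$. Hence, at $s=0$, the sum in (\ref{e:rep}) is tight, and its limit laws are invariant under conjugation by $\1_L\oplus U(m)$. Taking $y$ and then $R$ large, the same is true of $\bF(0)_{KK}$. By (\ref{e:cayley}) it is true of $\bW$.

Fix a subsequential limit law of $\bW$, and let $\mathcal{G}\subset U(k)$ be the group of left multiplications preserving it. We have just shown that $\mathcal{G}$ is normalized by $\1_L\oplus U(m)$. By Lemma \ref{l:red}(b) it contains all permutation matrices. A transposition of two indices of $S$ is a reflection, so $\mathcal{G}$ contains every reflection $\1-2vv^\dagger$ with $v$ a unit vector supported on those two indices. Products of two such reflections make up $SU(2)$. Conjugating by permutations, $\mathcal{G}$ contains the copy of $SU(2)$ on every pair of indices, and these generate $SU(k)$.

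The limit law is therefore unchanged when we multiply on the left by an independent Haar distributed $\bG\in SU(k)$. Since $e^{i\phi/k}\bG$ is Haar distributed on $U(k)$, the result follows.
\end{proof}

Multiplying $\bU$ by $e^{i\phi/N}$ and $\bW$ by $e^{i\phi/k}$ translates both $\mu_\bU$ and $\mu_\bW$ by $\phi$. So Proposition \ref{p:samp} gives, for each $g\in C_c(\mathbb{R})$,
\begin{align}
\nonumber \mu_{e^{i\phi/N}\bU}(g)-\mu_{e^{i\phi/k}\bW}(g)\to0
\end{align}
in probability as $m\to\infty$, uniformly in $N$. The first measure has the same law as $\mu_\bU$, which is tight by (\ref{e:avg}). By Proposition \ref{p:haar}, the second term converges as $N\to\infty$ to the corresponding quantity for a Haar matrix of size $k$, jointly for finitely many $g$ once $k$ is large. Every subsequential limit of $\mu_\bU$ is thus the limit, as $k\to\infty$, of the measures attached to Haar matrices. We have proved the following.

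\begin{proposition}
\label{p:mu}
The measure $\mu_\bU$ converges in distribution, and its limit is the same as for Haar distributed unitary matrices.
\end{proposition}

\subsection{Truncations}

For $L=0$, Proposition \ref{p:mu} says that $\Xi_0(\bU)\to\Xi_0^\infty$. For $L\geq1$, Jacobi's identity for complementary minors gives
\begin{align}
\nonumber \frac{\det(\1-e^{-s/N}\bT)}{\det(\1-e^{-s/N}\bU)}=\det\big((\1-e^{-s/N}\bU)^{-1}\big)_{JJ}=\det\frac{\1+\bF(s)_{JJ}}{2}.
\end{align}
So in a disk $|s|<r$, and for large $N$, the points of $\Xi_L(\bU)$ are the zeros of the analytic function
\begin{align}
\nonumber Z(s)=\det\big(\1+\bF(s)_{JJ}\big)\prod_{|x_\lambda|<r}(s-ix_\lambda).
\end{align}
By (\ref{e:avg}), the limit of $\mu_\bU$ almost surely has no atom at $\pm r$ or $\pm R$. Also $f_s(x)\to2/(s-ix)$. Hence the sum in (\ref{e:rep}) with $K=J$ converges in distribution as a continuous function on the circle $|s|=r$, jointly with the product in $Z$. The limit depends only on the limit of $\mu_\bU$. The error in (\ref{e:rep}) is small in probability, uniformly in $N$, when $y$ and $R/y$ are large. So $Z$ converges in distribution on the circle, and by the maximum principle in the disk.

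A Haar matrix has the form $e^{i\theta}\bP\bV$ with an independent random $\bV$, so (\ref{e:rep}) holds for it too. By Proposition \ref{p:mu}, the limit of $Z$ is then the same as in the Haar case. It is not identically zero, because $|\det(\1+\bF(s)_{JJ})|\geq1$ when $\re s>0$. Hurwitz's theorem now shows that $\Xi_L(\bU)$ has the same limit as for Haar measure, namely the process with kernel (\ref{e:kernel}).

This proves the first statement of Theorem \ref{t:main}, and that (i) implies (ii) in Theorem \ref{t:sharp}.

\subsection{A single matrix}
\label{s:single}

Let $\mathcal{L}_N$ be the law of $\Xi_L(\bU)$ conditional on everything except $\theta$. It is invariant under vertical translations. If $\Xi_L(\bU)\to\Xi_L^\infty$, then the random laws $\mathcal{L}_N$ are tight. Any subsequential limit is a random translation invariant law whose mean is the law of $\Xi_L^\infty$.

The kernel of $\Xi_L^\infty$ tends to zero as its arguments separate vertically, by the Riemann--Lebesgue lemma. So this process is mixing, and its law is an extreme point of the set of invariant laws. Hence $\mathcal{L}_N$ converges to it in probability. This completes the proof of Theorem \ref{t:main}.

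\begin{proof}[Proof of Corollary \ref{c:gaps}]
Let $g_1,\dots,g_N$ be the spacings of the $x_\lambda$ around the circle. The $\mathcal{L}_N$-probability that an interval of length $t$ is empty equals $(2\pi N)^{-1}\sum_j(g_j-t)_+$. This is convex in $t$, and it converges in probability to the smooth gap probability $E(t)$ of the sine process. So the derivatives converge too, that is, $N^{-1}\#\{j:g_j>t\}\to-2\pi E'(t)$. This is the tail of the Gaudin--Mehta distribution with mean $2\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:gs}]
The Gram--Schmidt procedure commutes with permutations of the rows, so $\bQ$ has the same law as $\bP\bQ$. The $j$th column $X_j$ of $\bX$ satisfies $\|X_j\|^2/N\to1$ and $\max_a|X_{aj}|^2/N\to0$ in probability. Its projection onto the first $j-1$ columns of $\bQ$ has mean square $j-1$. Hence $\max_a|Q_{aj}|\to0$ in probability, uniformly for $j\leq\sqrt N$. With probability tending to one we then have
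\begin{align}
\nonumber \Delta(\bQ)\geq\sum_{j\leq\sqrt N}\big(1-\max_a|Q_{aj}|^2\big)\geq\sqrt N/2 .
\end{align}
Now condition on $\bQ$ and apply Theorem \ref{t:main} to $\bP\bQ$.
\end{proof}

\section{Nearly monomial matrices}
\label{s:nec}

In Theorem \ref{t:sharp} it is clear that (ii) implies (iii), so it remains to show that (iii) implies (i). Let $\bU=\bD\bP\bV$, and suppose that $\Delta(\bV)\leq\Delta_*$ along a subsequence. We will find a power of $\bU$ whose trace is too large for the sine process.

Take $\bM$ from Lemma \ref{l:dist} and put $\bU^0=\bD\bP\bM$. Run the chain (\ref{e:step}) from $\bV$ and from $\bM$ with the same choices of $(a,b,\omega)$, and call the $p\times p$ states $\bW$ and $\bW^0$. The matrix $\bW^0$ remains monomial. We follow the quantity
\begin{align}
\nonumber \tau=p-\Tr\bW^{0\dagger}\bW,
\end{align}
which starts in $[0,2\Delta_*]$. To compute one step we may multiply both matrices on the left by $\bW^{0\dagger}$, and so assume $\bW^0=\1$. Put $d_a=1-|W_{aa}|^2$. Then $\|\bW-\1\|_{\HS}^2$ and $\sum_ad_a$ are both at most $2|\tau|$. From (\ref{e:step}),
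\begin{align}
\nonumber \tau'-\tau=\begin{cases}-(1-W_{aa})(1-W_{bb})-\overline\omega W_{ba}-\zeta\Big(tW_{aa}W_{bb}+\sum\limits_{i\neq a,b}W_{ai}W_{ib}\Big),&a\neq b,\\ -(1-W_{aa})-\zeta\sum\limits_{i\neq a}W_{ai}W_{ia},&a=b.\end{cases}
\end{align}
The terms containing $\overline\omega$ or $\zeta$ have mean zero, so
\begin{align}
\nonumber \E(\tau'-\tau)=-p^{-2}\Big(\tau^2+\tau-\sum_a(1-W_{aa})^2\Big).
\end{align}
By (\ref{e:zeta}) and the Cauchy--Schwarz inequality, the term containing $\zeta$ has mean square at most $d_a$ when $a=b$, and at most $C(|t|^2+d_ad_b)$ when $a\neq b$. (If $|t|^2>1/2$, use that the bracket is at most $2(1-|t|^2)$ in modulus.) Therefore
\begin{align}
\nonumber |\E(\tau'-\tau)|+\E|\tau'-\tau|^2\leq C(|\tau|+|\tau|^2)/p^2 .
\end{align}

By Lemma \ref{l:stop}, at size $m$ we have $|\tau|\leq2\Delta_*+1$ outside an event of probability $O(1/m)$, and always $\re\tau\leq2m$. So we can fix $m$, depending only on $\Delta_*$, such that $\E\re\tau\leq m/2$ at that size. Now let $\bW=\cR_S(\bU)$ and $\bW^0=\cR_S(\bU^0)$ for a uniform set $S$ of $m$ indices. The law of this pair is invariant under simultaneous permutations of the rows, and so
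\begin{align}
\label{e:overlap} \re\E\sum_{j\in S}\overline{W^0_{jj}}\,W_{jj}=\frac1m\,\re\E\Tr\bW^{0\dagger}\bW\geq\frac12 .
\end{align}

Condition on $\bP$ and $S$, and let $\omega_1,\dots,\omega_N$ be the entries of $\bD$. Let $\mathcal{O}$ be the cycle through $j$ of the permutation underlying $\bU^0$, let $\ell$ be its length, and put $\omega_{\mathcal{O}}=\prod_{a\in\mathcal{O}}\omega_a$. Let $c_{\mathcal{O}}$ be the coefficient of $\omega_{\mathcal{O}}$ in $(\bU^\ell)_{jj}$. It comes from the closed paths that visit each point of $\mathcal{O}$ exactly once and visit no other point. The coefficient of $\omega_{\mathcal{O}}$ in $\Tr\bU^\ell$ is $\ell c_{\mathcal{O}}$. Hence
\begin{align}
\nonumber |c_{\mathcal{O}}|\leq1,\qquad\ell\,|c_{\mathcal{O}}|\leq\mathbb{E}_\omega|\Tr\bU^\ell| .
\end{align}

The entry $W^0_{jj}$ vanishes unless $\mathcal{O}\cap S=\{j\}$, and in that case it is a unimodular constant times $\omega_{\mathcal{O}}$. Expanding $\cR_S(\rho\bU)_{jj}$ as a sum over paths, and letting $\rho\to1$, we then find $|\mathbb{E}_\omega\overline{W^0_{jj}}W_{jj}|=|c_{\mathcal{O}}|$. By (\ref{e:overlap}), $\E|c_{\mathcal{O}}|\geq1/(2m)$ for a uniformly chosen $j$. Since $\ell$ is uniform on $\{1,\dots,N\}$, the cycles with $\ell\leq N/(4m)$ contribute at most half of this lower bound. Thus
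\begin{align}
\label{e:bragg} \E\max_{N/(4m)\leq\ell\leq N}\frac1N|\Tr\bU^\ell|\geq\frac1{16m^2}.
\end{align}

Now suppose that (iii) holds. Let the $x_\lambda$ be the rescaled eigenangles of $e^{i\theta}\bU$. Each lies in $[0,R]$ with $\theta$-probability $R/(2\pi N)$, which gives
\begin{align}
\nonumber \frac1N|\Tr\bU^\ell|\leq\Psi_N(\ell/N),\qquad\Psi_N(t):=\mathbb{E}_\theta\Big|\frac{2\pi}{R}\sum_{0\leq x_\lambda\leq R}e^{itx_\lambda}\Big| .
\end{align}
By Section \ref{s:single} the conditional law of these points converges in probability to the sine process. The number of points in $[0,R]$ has the same mean before and after the limit, so it is uniformly integrable. Also $\Psi_N$ is $R$-Lipschitz. Hence $\Psi_N$ converges in probability, uniformly on $[0,1]$, to its value for the sine process.

For that process, and $t\geq1/(4m)$, the normalized sum has mean at most $8m/R$ in modulus. Its variance is at most the Poisson value $2\pi/R$, since the process is determinantal with a projection kernel. The upper limit of the left hand side of (\ref{e:bragg}) is therefore at most $8m/R+\sqrt{2\pi/R}$. For large $R$ this is a contradiction, and Theorem \ref{t:sharp} is proved.

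\section{Discussion}

For the plane and the sphere, universality has been sought among matrices with independent entries. We have seen that for the anti-sphere, with a fixed number of deleted rows, the relevant property is exchangeability. The iid model of Corollary \ref{c:gs} is one member of a class that also contains sparse matrices, and matrices whose only randomness is the order of their rows. With random phases, Theorem \ref{t:sharp} gives the exact boundary of this class.

Several questions remain open. We expect that the logarithm in Theorem \ref{t:main} can be removed; it enters only through the term $C/p$ in Lemma \ref{l:drift}. Without phases the angle $\theta$ cannot be fixed arbitrarily, since the spectrum of a real matrix is symmetric about the real axis. At the points $\pm1$ one expects, under further conditions on $\bV$, the Pfaffian correlations of \cite{KhorSommZycz2010}. We have not treated these points, nor the real quaternion case, in which the rows are shuffled in pairs.

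Lastly, our results concern the layer of width $1/N$ at the unit circle, which holds almost all of the eigenvalues when $L$ is fixed. They make no claim about the correlations in the interior of the disk, or about truncations with $L$ proportional to $N$. There the exact averaging formula (\ref{e:avg}) has no radial analogue, and another way of identifying the local density would be needed.

\end{document}
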